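\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\us}{u^\sharp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title[Failure of soliton resolution for Klein--Gordon equations]{On spreading oscillons and the failure of soliton resolution for Klein--Gordon equations}
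\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that soliton resolution fails for the real focusing cubic Klein--Gordon equation in the plane, and for the focusing power $|u|^{4/n}u$ in each dimension $1\le n\le4$. These equations have a bounded, radial, forward global solution which emits no radiation and contains no soliton. It oscillates with frequency tending to the mass, and its energy stays in a region of radius $t^{1/3}$. Thus the weakly localized part in the decomposition of Soffer and Wu can spread, even for an autonomous and Poincar\'e invariant equation. The phenomenon persists under higher order perturbations of the nonlinearity, and it occurs for equations with coercive energy and no solitons. The proof combines an approximately invariant manifold, accurate to all orders, with a polynomial bound for the linearized flow.
\end{abstract}
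\maketitle

\section{Introduction}

\subsection{Setup}
Let $1\le n\le4$ and $\Box=\partial_t^2-\Delta$. We study real solutions of
\begin{equation}\tag{KG}\label{KG}
(\Box+1)u=f(u),\qquad \vec u(t):=(u(t),\partial_tu(t))\in\Hi:=H^1(\R^n)\times L^2(\R^n).
\end{equation}
The conserved energy is $E(\vec u)=\frac12\|\vec u\|_\Hi^2-\int_{\R^n}\int_0^{u}f$. The free flow is denoted by $U_0(t,s)$. We write $D=-i\nabla$ and $\jap\xi=(1+|\xi|^2)^{1/2}$. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\R^n)$. A quantity is $O(\e^\infty)$ if it is $O(\e^K)$ for every $K$, and similarly for $O(t^{-\infty})$. When $n=1$, radial means even.

A \emph{soliton} of \eqref{KG} is a Lorentz transform of a nonzero stationary solution in $H^1$. The soliton resolution conjecture predicts that a solution which is bounded in $\Hi$ for $t\ge0$ satisfies
\begin{equation}\label{SR}
\vec u(t)=U_0(t,0)\vec u_++\sum_{j=1}^J\vec\phi_j(\cdot-x_j(t))+o_\Hi(1),\qquad t\to\infty,
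\end{equation}
where the $\vec\phi_j$ are the data of solitons. For very general localized interactions, Soffer and Wu \cite{SW} proved a decomposition in which the sum is replaced by a \emph{weakly localized} part, whose size may grow like a power of $t$. They left open whether such growth takes place. We show that it does, for some of the most familiar equations of the form \eqref{KG}, and that \eqref{SR} is false for them.

\subsection{Assumptions and examples}
Throughout, $p=1+\frac4n$.

\begin{assumption}\label{asp:f}
We have $f(u)=|u|^{p-1}u\,g(|u|^{p-1})$, where $g\in C^\infty([0,\infty))$ and $g(0)=1$. If $n=4$, then $g$ is constant outside a bounded interval.
\end{assumption}

For $n=2$ this class consists of all smooth odd functions $f(u)=u^3+O(u^5)$.

Let $Q\in H^1(\R^n)$ be the positive radial solution of $-\Delta Q+Q=Q^p$, and set
\[
M=\int Q^2,\qquad X=\int Q^{2p},\qquad Y=\int|y|^2Q^2 .
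\]
Write $|\sin\Theta|^{p-1}\sin\Theta=\sum_{j\text{ odd}}c_j\sin j\Theta$, and define
\begin{equation}\label{constants}
\gamma=c_1^{-n/4},\qquad \mu=\sum_{j\ge3}\frac{c_j^2}{j^2-1},\qquad
\nu=\frac1{c_1^2}\Big(\frac{2g'(0)}\pi\int_0^\pi\sin^{2p}\Theta\,d\Theta-p\mu\Big).
\end{equation}

\begin{assumption}\label{asp:k}
The constant
\[
\kappa:=\frac1Y\Big(\frac M2+\frac{2\nu X}p\Big)
\]
is positive.
\end{assumption}

This is an open condition, of the form $g'(0)>\beta_n$. We prove in Section~\ref{sec:ex} that $\beta_n<0$. In particular, both assumptions hold in the following cases.

\begin{example}[Pure powers]\label{ex:power}
The nonlinearity $f(u)=|u|^{4/n}u$. This is $u^5$ on $\R$, $u^3$ on $\R^2$, $|u|^{4/3}u$ on $\R^3$, and $|u|u$ on $\R^4$.
\end{example}

\begin{example}[An equation without solitons]\label{ex:nosol}
The nonlinearity $f(u)=u^3-u^7$ on $\R^2$.
\end{example}

\subsection{Main results}

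\begin{theorem}[Spreading oscillons]\label{thm1}
Under Assumptions \ref{asp:f} and \ref{asp:k}, equation \eqref{KG} has a real radial solution $\vec u\in C([0,\infty);\Hi)$ with the following properties. There are functions $\lambda(t)$ and $\theta(t)$ satisfying
\[
\lambda(t)=\Big(\frac{9\kappa}2\Big)^{1/6}t^{1/3}+O(1),\qquad \theta'(t)=\sqrt{1-\lambda(t)^{-2}},
\]
such that, as $t\to\infty$,
\begin{equation}\label{profile}
\Big\|\vec u(t)-\frac\gamma{\lambda(t)^{n/2}}\,Q\Big(\frac x{\lambda(t)}\Big)\big(\sin\theta(t),\cos\theta(t)\big)\Big\|_\Hi\lesssim t^{-1/3}.
\end{equation}
For every $N\ge0$,
\begin{equation}\label{moments}
\lambda(t)^{-N}\int|x|^N\big(|\partial_tu|^2+|\nabla u|^2+u^2\big)\,dx\longrightarrow\gamma^2\int|y|^NQ^2\,dy .
\end{equation}
The energy of $u$ is $\gamma^2M/2$. If $n\le3$, then $\|u(t)\|_{L^\infty}\lesssim t^{-n/6}$. If $n\le2$, the initial data are Schwartz functions.
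\end{theorem}

In dimensions one and two, the oscillon can be accompanied by radiation of any size.

\begin{theorem}[Oscillon and free wave]\label{thm2}
Let $n\le2$, and let $u$ be the solution of Theorem~\ref{thm1}. Let $\vec u_+$ be real and radial, with Fourier transform in $C_c^\infty(\R^n\setminus\{0\})$. Then \eqref{KG} has a solution $\tilde u$ on some interval $[t_0,\infty)$ such that
\[
\|\vec{\tilde u}(t)-U_0(t,0)\vec u_+-\vec u(t)\|_\Hi\to0\qquad\text{as }t\to\infty .
\]
\end{theorem}

\begin{corollary}[Failure of soliton resolution]\label{cor1}
Let $u$ be any of the solutions in Theorems \ref{thm1} and \ref{thm2}. For every $\vec v\in\Hi$, every compact set $\mathcal K\subset\Hi$ and every $J\ge0$,
\[
\liminf_{t\to\infty}\ \inf_{\vec\phi_j\in\mathcal K,\ x_j\in\R^n}\Big\|\vec u(t)-U_0(t,0)\vec v-\sum_{j=1}^J\vec\phi_j(\cdot-x_j)\Big\|_\Hi\ge\gamma\|Q\| .
\]
Thus \eqref{SR} fails along every sequence of times. It still fails if the solitons are replaced by breathers, or by any other profiles ranging over a compact set.
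\end{corollary}

\begin{remark}\label{rem:SW}
The solution of Theorem~\ref{thm1} satisfies $\sup_{t\ge0}\|\jap x^2f(u(t))\|<\infty$. It is therefore covered by the theory of local interactions in \cite{SW}, which bounds the size of its weakly localized part by $t^{1/2+}$. Its free channel wave operator, the weak limit of $U_0(0,t)\vec u(t)$, is zero. So the whole solution is weakly localized, and \eqref{moments} gives its exact size.
\end{remark}

\begin{remark}
We do not treat mass-supercritical nonlinearities, such as $u^3$ on $\R^3$. We do not treat the case $\kappa\le0$, which contains the planar sine-Gordon equation. Our results make no assertion about generic initial data.
\end{remark}

\subsection{The background}\label{sec:back}
For general formulations of soliton resolution, see Soffer \cite{Sof} and Tao \cite{Tao}. For the energy-critical wave equation, resolution is known in the radial case \cite{DKM,JL}, and along sequences of times without symmetry \cite{DJKM,CHS2}. Chen, Holmer and Shen \cite{CHS1} recently showed that a nonradial profile of that equation need not converge. Their solution remains close to the set of stationary states after its radiation is removed. The obstruction in Corollary~\ref{cor1} is of a different kind.

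For Klein--Gordon equations, radial resolution is known in the presence of damping \cite{BRS}. Without damping, the dynamics has been classified below the ground state energy \cite{IMN} and slightly above it \cite{NS}, for mass-supercritical powers. For the mass-critical powers considered here, scattering below the ground state was proved by Killip, Stovall and Visan \cite{KSV} when $n=2$, and by Cheng, Guo and Masaki \cite{CGM} when $n\ge3$. The ground state energy is $M/2$. For the planar cubic equation, our solution has $\frac43$ times this energy.

For data of arbitrary size, the general results give weaker forms of \eqref{SR}. Tao \cite{Tao} constructed an attractor, compact modulo translations and superposition, for mass-supercritical Schr\"odinger equations in dimensions $n\ge5$. Liu and Soffer \cite{LS} and Soffer and Wu \cite{SW} obtained a free wave plus a weakly localized part. Hassell, Jia and Wu \cite{HJW} formulate a weak resolution conjecture which likewise allows sublinear spreading. Corollary~\ref{cor1} shows that any general theorem for \eqref{KG} has to allow it. In \cite{SW} a spreading solution is expected to keep a nucleus of fixed size, with critical nonlinearities as the exception. Equation \eqref{KG} has no scaling symmetry, but our nonlinearities become critical in the nonrelativistic limit, and our solution has no nucleus.

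Long-lived localized oscillations of real scalar fields are called \emph{oscillons} in physics. Small oscillons have formal time-periodic expansions to all orders, and they radiate at a rate which is smaller than every power of the amplitude. See Segur and Kruskal \cite{SK}, and \cite{GGSZ} for a rigorous treatment on the line. Fodor, Forg\'acs, Horv\'ath and Luk\'acs \cite{FFHL} computed these expansions in higher dimensions. In the plane they found that the energy has a positive limit as the amplitude tends to zero. The constant $\kappa$ measures the first correction to this limit.

Our starting point is that radiation beyond all orders cannot obstruct an oscillon whose amplitude decays like a power of $t$. At the critical value of the energy, the width obeys to leading order
\[
\lambda''=-\kappa\lambda^{-5}.
\]
When $\kappa>0$, the zero energy orbit of this equation is $\lambda=(9\kappa/2)^{1/6}t^{1/3}$.

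Several of the tools are borrowed. The two-scale ansatz is that of Whitham \cite{Wh}. Reduced equations of the above type for perturbed critical Schr\"odinger equations appear in Fibich and Papanicolaou \cite{FP}, and were used to construct minimal mass blow-up by Le Coz, Martel and Rapha\"el \cite{LMR}. Solving backward from large times goes back to Merle \cite{Me}, and absorbing polynomial losses by a very accurate ansatz to Bourgain and Wang \cite{BW}. For scale-invariant equations, exact solitons which flatten as $t\to\infty$ were constructed in \cite{DK,MP}.

In the present problem there is no exact family of solutions to modulate and no conserved charge. Moreover, the linearized potential oscillates in time, is not integrable in time, and can resonate with waves of frequency of order one. Section~\ref{sec:app} constructs a substitute for the missing family. Section~\ref{sec:lin} controls the linearized flow by a normal form and a propagation estimate.

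\section{Preliminaries}

If $n\le3$, we may alter $g$ so that it is constant outside a bounded interval, because the solutions we construct tend to zero in $L^\infty$. Since $p\ge2$, we then have in all cases
\begin{equation}\label{fLip}
|f'(u)-f'(v)|\lesssim(|u|+|v|)^{p-2}|u-v|.
\end{equation}
For $n\le4$ we have $H^1\subset L^4\cap L^{2p}$. Hence $f:H^1\to L^2$ is Lipschitz on bounded sets, and \eqref{KG} is locally well posed in $\Hi$. By energy conservation, small data give global solutions whose norm stays comparable to its initial value.

\subsection{The ground state}
Set
\[
L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1},\qquad\Lambda=\tfrac n2+y\cdot\nabla .
\]
We use the following classical facts \cite{We,Kw}; see also \cite{LMR}. The function $Q$ is smooth and comparable to $\jap y^{-(n-1)/2}e^{-|y|}$, and $|\partial^\alpha Q|\lesssim Q$. We have $\int Q^{p+1}=(1+\frac n2)M$. The operator $L_+$ is invertible on radial functions, is nonnegative on $\{Q\}^\perp$, and satisfies $L_+\Lambda Q=-2Q$. With $\rho=L_+^{-1}(|y|^2Q)$, there are $c,C>0$ such that, for real radial $a,b\in H^1$,
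\begin{equation}\label{Wein}
(L_+a,a)+(L_-b,b)\ge c\|a+ib\|_{H^1}^2-C\big[(a,Q)^2+(a,|y|^2Q)^2+(b,\rho)^2\big].
\end{equation}
From $L_+^{-1}Q=-\frac12\Lambda Q$ and integration by parts,
\begin{equation}\label{pair}
(\rho,Q)=\frac Y2,\qquad (L_+^{-1}Q^{2p-1},Q)=-\frac Xp .
\end{equation}

Let $\mathcal P$ be the space of smooth radial functions each of whose derivatives grows at most polynomially. Let $\Y=Q\mathcal P$. For $r\in\mathbb N$, let $\Y^r$ be the space of functions $F(\Theta,y)$, radial in $y$, with $F(\Theta+\pi,y)=-F(\Theta,y)$, such that for every $\alpha$ there is $m$ with
\[
\|\partial_y^\alpha F(\cdot,y)\|_{W^{r,\infty}(\R)}\lesssim\jap y^mQ(y).
\]
The \emph{sine} and \emph{cosine components} of $F$ are its Fourier coefficients along $\sin\Theta$ and $\cos\Theta$.

\begin{lemma}\label{lem:inv}
\begin{enumerate}
\item[(i)] $L_+^{-1}$ maps $\Y$ into $\Y$.
\item[(ii)] If $F\in\Y$ and $(F,Q)=0$, there is $S\in\mathcal P$ with $-Q^{-1}\dv(Q^2\nabla S)=F$.
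\item[(iii)] If the sine and cosine components of $F\in\Y^1$ vanish, there is a unique $V\in\Y^3$ with zero sine component such that $(\partial_\Theta^2+1)V=F$ and $V|_{\Theta=0}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the function $h=L_+^{-1}F$ has bounded derivatives by elliptic regularity. Since $p\ge2$, we have $F+pQ^{p-1}h\in\Y$. The kernel of $(1-\Delta)^{-1}$ preserves $\Y$, so $h\in\Y$. For (ii), take $S(0)=0$ and
\[
S'(r)=r^{1-n}Q(r)^{-2}\int_r^\infty Q(s)F(s)s^{n-1}\,ds .
\]
For (iii), the function $\int_0^\Theta\sin(\Theta-s)F(s)\,ds$ vanishes together with its derivative at $0$ and at $\pi$, so it is antiperiodic. Subtract its projection on $\sin\Theta$.
\end{proof}

\subsection{A norm adapted to the threshold}
Let $v(\xi)=\xi/\jap\xi$ be the group velocity. For $0<\e<1$, define
\[
\|\zeta\|_*^2=\|v(D)\zeta\|^2+\e^2\|\zeta\|^2,\qquad q(x)=\e^2Q^{p-1}(\e x).
\]
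We write $O_*(\delta)$ for a real-linear operator whose norm with respect to $\|\cdot\|_*$ is $O(\delta)$, uniformly in $\e$. Complex conjugation and bounded Fourier multipliers are $O_*(1)$.

\begin{lemma}\label{lem:star}
If $|W|\le\delta$ and $|\nabla W|\le\e\delta$, then multiplication by $W$ is $O_*(\delta)$. Moreover, $[\jap D,q]=O_*(\e^3)$.
\end{lemma}

\begin{proof}
Split $\zeta=\zeta_1+\zeta_2$ into frequencies $|\xi|\le1$ and $|\xi|>1$. Then
\[
\|v(D)(W\zeta)\|\le\|\nabla(W\zeta_1)\|+\|W\zeta_2\|\lesssim\delta\|\zeta\|_* .
\]
This proves the first statement. The same argument shows that $e^{i\eta\cdot x}$ is $O_*(1+|\eta|/\e)$. Now $[\jap D,e^{i\eta\cdot x}]=e^{i\eta\cdot x}(\jap{D+\eta}-\jap D)$, and the last multiplier is bounded by $|\eta|$. Integrate against $\hat q(\eta)$ and use $\int|\eta|^j|\hat q(\eta)|\,d\eta\lesssim\e^{2+j}$.
\end{proof}

\section{Construction of the approximate solution}\label{sec:app}

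\subsection{The formal expansion}
We look for a family of functions, with four real parameters $\theta,\e,B,A$, of the form
\begin{equation}\label{ansatz}
u=\e^{n/2}\,\Phi(\Theta,y;\e,B,A),\qquad y=\e x,\qquad\Theta=\theta+\e S(y;\e,B,A).
\end{equation}
The parameters evolve according to
\begin{equation}\label{ODE}
\theta'=\omega:=\sqrt{1-\e^2},\qquad\e'=-B\e^4,\qquad B'=\e^3A,\qquad A'=\e^3G(\e,B,A).
\end{equation}
The unknowns are $\Phi$, $S$ and $G$. We will keep the zeros of $\Phi$ at $\Theta\in\pi\mathbb Z$. This allows us to expand $f(u)$ to all orders even when $f$ is not smooth at zero.

At fixed $x$, the time derivative of $\e^mh(y;\e,B,A)$ is $\e^{m+3}\mathcal D_mh$, where
\[
\mathcal D_m=-B(m+y\cdot\nabla+\e\partial_\e)+A\partial_B+G\partial_A .
\]
In particular,
\[
\Theta_t=\omega+\e^4\mathcal D_1S,\qquad\Theta_{tt}=B\e^5/\omega+\e^7\mathcal D_4\mathcal D_1S .
\]
With $\nabla$ and $\Delta$ now acting in $y$, the chain rule gives $(\Box+1)u-f(u)=\e^{n/2}\mathcal R$, where
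\begin{equation}\label{res}
\begin{aligned}
\mathcal R={}&(\partial_\Theta^2+1)\Phi-\e^2\Big[\Phi_{\Theta\Theta}+\Delta\Phi+|\Phi|^{p-1}\Phi\,g(\e^2|\Phi|^{p-1})\Big]\\
&+\e^3\Big[2\Theta_t\mathcal D_{n/2}-2\nabla S\cdot\nabla-\Delta S+\e^{-3}\Theta_{tt}\Big]\Phi_\Theta\\
&+\e^4\Big[2\omega\mathcal D_1S-|\nabla S|^2+\e^4(\mathcal D_1S)^2\Big]\Phi_{\Theta\Theta}
+\e^6\mathcal D_{n/2+3}\mathcal D_{n/2}\Phi .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:formal}
There are formal series $\Phi=\sum\e^k\Phi_k$, $S=\sum\e^kS_k$ and $G=\sum\e^kG_k$ for which $\mathcal R=0$. Their coefficients are polynomials in $(B,A)$, with values in $\Y^3$, $\mathcal P$ and $\R$ respectively, and each $\Phi_k$ vanishes at $\Theta=0$. Furthermore,
\begin{gather}
\Phi_0=\gamma Q\sin\Theta,\quad S_0=-\tfrac12B|y|^2,\quad\Phi_1=S_1=0,\quad\partial_A\Phi_2=-\gamma\rho\sin\Theta,\label{lead}\\
G_0=6AB-4B^3+2\kappa B.\label{G0}
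\end{gather}
\end{proposition}

\begin{proof}
Write $\Phi_k=R_k(y)\sin\Theta+V_k$, where $V_k$ has zero sine component and vanishes at $\Theta=0$. Take $\Phi_0,\Phi_1,S_0,S_1$ as in \eqref{lead}. The quotients $\Phi_k/\Phi_0$ and their $y$-derivatives lie in $W^{1,\infty}_\Theta$, with polynomial bounds in $y$. If $\Phi=\Phi_0(1+h)$, the nonlinear term equals
\begin{equation}\label{nonlin}
|\Phi_0|^{p-1}\Phi_0\,(1+h)^p\,g\big(\e^2|\Phi_0|^{p-1}(1+h)^{p-1}\big).
\end{equation}
Its Taylor coefficients in $\e$ therefore belong to $\Y^1$. So the coefficient of $\e^m$ in $\mathcal R$ has the form
\[
\mathcal R_m=(\partial_\Theta^2+1)V_m+F_m,\qquad F_m\in\Y^1 .
\]

\smallskip
\noindent\emph{The first orders.} We have $F_0=F_1=0$. Since $c_1\gamma^{p-1}=1$, the function $R_0=\gamma Q$ solves $-\Delta R_0+R_0=c_1R_0^p$. Hence $\mathcal R_2=0$ if
\[
V_2=-R_0^p\sum_{j\ge3}\frac{c_j\sin j\Theta}{j^2-1}.
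\]
This function does not depend on $(B,A)$. Next, $\mathcal D_{n/2}R_0=-B\Lambda R_0$ and $-2\nabla S_0\cdot\nabla-\Delta S_0=2B\Lambda$. Thus $F_3=0$, and we take $V_3=0$. The second line of \eqref{res} contributes nothing to $F_4$, so $F_4$ is odd in $\Theta$ and has no cosine component.

At leading order, $2\mathcal D_1S_0-|\nabla S_0|^2=(2B^2-A)|y|^2$. The sine component of $p|\Phi_0|^{p-1}V_2$ is $-p\mu R_0^{2p-1}$. By \eqref{constants}, the sine component of $F_4$ is
\[
L_+R_2-\gamma(2B^2-A)|y|^2Q-\gamma\nu Q^{2p-1}.
\]
It vanishes for
\begin{equation}\label{R2}
R_2=\gamma(2B^2-A)\rho+\gamma\nu L_+^{-1}Q^{2p-1}.
\end{equation}
This gives the last identity in \eqref{lead}. By \eqref{pair} and the definition of $\kappa$,
\begin{equation}\label{R2R0}
(R_2,R_0)=\gamma^2\Big[\frac Y2(2B^2-A-\kappa)+\frac M4\Big].
\end{equation}
The cosine component of $F_5$ comes only from the second line of \eqref{res}. It equals
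\[
-R_0^{-1}\dv(R_0^2\nabla S_2)+2(-2B+A\partial_B+G_0\partial_A)R_2+B(\Lambda+1)R_0 .
\]
By Lemma~\ref{lem:inv}(ii), we can choose $S_2$ to make it vanish if the sum of the last two terms is orthogonal to $R_0$. Since $(\Lambda R_0,R_0)=0$, identity \eqref{R2R0} turns this condition into
\[
(-2B+A\partial_B+G_0\partial_A)(2B^2-A-\kappa)=0 .
\]
This is \eqref{G0}.

\smallskip
\noindent\emph{The general order.} The functions $\Phi_0,\Phi_1,S_0,S_1$ do not depend on $A$. Hence, by \eqref{res}, $F_m$ involves only $\Phi_j$ with $j\le m-2$, $S_j$ with $j\le m-3$, and $G_j$ with $j\le m-5$. For $m\ge5$, its sine and cosine components are respectively
\begin{gather}
L_+R_{m-2}+\cdots,\label{sine}\\
-R_0^{-1}\dv(R_0^2\nabla S_{m-3})+2G_{m-5}\,\partial_AR_2+\cdots,\label{cosine}
\end{gather}
where the omitted terms depend only on
\[
V_{m-2},\qquad\Phi_j\ (j\le m-3),\qquad S_j\ (j\le m-4),\qquad G_j\ (j\le m-6).
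\]
Indeed, $R_{m-2}$ appears in $F_m$ multiplied by odd functions of $\Theta$, while $S_{m-3}$ and $G_{m-5}$ appear multiplied by $\cos\Theta$.

Suppose that, for some $k\ge3$, we have chosen $\Phi_j$ and $S_j$ for $j<k$, together with $V_k$ and with $G_j$ for $j\le k-3$. Suppose also that $\mathcal R_m=0$ for $m\le k$, that the sine component of $F_m$ vanishes for $m\le k+1$, and that its cosine component vanishes for $m\le k+2$. We have just verified this for $k=3$.

Both components of $F_{k+1}$ vanish, so Lemma~\ref{lem:inv}(iii) gives $V_{k+1}$ with $\mathcal R_{k+1}=0$. Lemma~\ref{lem:inv}(i) then gives $R_k$ for which \eqref{sine} vanishes with $m=k+2$. Finally, $(\partial_AR_2,R_0)=-\gamma^2Y/2$ is a nonzero constant. So there is a polynomial $G_{k-2}$ for which \eqref{cosine}, with $m=k+3$, is orthogonal to $R_0$. Lemma~\ref{lem:inv}(ii) gives $S_k$ for which it vanishes. This completes the induction.
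\end{proof}

\subsection{Summation and the spreading orbit}
Put $B_*=\sqrt{\kappa/2}$, and restrict $(B,A)$ to a compact neighborhood of $(B_*,0)$. Fix an even $\chi\in C_c^\infty(-2,2)$ which equals one on $[-1,1]$, and let $\ell=\log^2\e$.

In each of the three series, replace $\e^k$ by $\chi(\e/\e_k)\e^k$. On the region $|y|\le2\ell$, the coefficients $\Phi_k/Q$ and $S_k$ and their derivatives are bounded by powers of $\ell$. As in Borel's lemma, if $\e_k\to0$ fast enough, then on this region the sums have the formal series as their asymptotic expansions. The expansions may be differentiated any number of times in $(y,\e,B,A)$ and up to three times in $\Theta$. The sum $G$ is smooth across $\e=0$. When $n\le2$, the $\Phi_k$ are trigonometric polynomials in $\Theta$, and we allow any number of $\Theta$-derivatives.

Multiply the sum $\Phi$ by $\chi(|y|/\ell)$, and let $\us(x;P)$ be the resulting function \eqref{ansatz}, where $P=(\theta,\log\e,B,A)$. Let $\V=\sum\V^j\partial_{P_j}$ be the vector field \eqref{ODE}. Set
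\[
\vec u^{\,\sharp}=(\us,\V\us),\qquad r=\V^2\us-\Delta\us+\us-f(\us).
\]
For a function $h$ of $y$, write $h_\e(x)=\e^{n/2}h(\e x)$.

\begin{lemma}\label{lem:app}
For small $\e$ the following statements hold.
\begin{enumerate}
\item[(i)] $\|r\|_{H^1}+\|\partial_Pr\|=O(\e^\infty)$, and $\|\partial_P\vec u^{\,\sharp}\|_\Hi\lesssim1$.
\item[(ii)] With $\varpi(\theta)=\frac p{c_1}|\sin\theta|^{p-1}$,
\[
f'(\us)=\varpi(\theta)q+W_1,\qquad|W_1|\lesssim\e^3,\qquad|\nabla_xW_1|\lesssim\e^4 .
\]
\item[(iii)] The function $z^\sharp=\V\us+i\jap D\us$ satisfies, with errors in $L^2$,
\begin{align*}
e^{-i\theta}z^\sharp&=\gamma Q_\e+O(\e),& e^{-i\theta}\partial_\theta z^\sharp&=i\gamma Q_\e+O(\e),\\
e^{-i\theta}\partial_Bz^\sharp&=-\tfrac i2\e\gamma(|y|^2Q)_\e+O(\e^2),& e^{-i\theta}\partial_Az^\sharp&=-\e^2\gamma\rho_\e+O(\e^3).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
On $|y|\ge\ell$ all the terms are $O(\e^\infty)$, by the exponential decay of $Q$. On $|y|\le\ell$ we have $\Phi=\Phi_0(1+h)$, with $h$ small in the algebra $W^{1,\infty}_\Theta$. Thus \eqref{nonlin} can be expanded by Taylor's formula in this algebra. By Proposition~\ref{prop:formal}, $\mathcal R$ and its first derivatives are $O(\e^\infty)$. This proves the bounds on $r$.

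On the same region, $h=\e^2\Phi_2/\Phi_0+O(\e^3\jap y^m)$ and $\Theta=\theta+\e S_0+O(\e^3\jap y^m)$ for some $m$, and these expansions can be differentiated. The function $|\sin\Theta|^{p-1}$ is Lipschitz, and $\nabla_x=\e\nabla_y$. This gives (ii). The bound on $\partial_P\vec u^{\,\sharp}$ and part (iii) follow from \eqref{lead}, the identity
\[
\V\us=\e^{n/2}(\Theta_t\Phi_\Theta+\e^3\mathcal D_{n/2}\Phi),
\]
and the inequality $\|(\jap D-1)\phi\|\le\|\nabla\phi\|$.
\end{proof}

\begin{lemma}\label{lem:orbit}
System \eqref{ODE} has a solution, defined for large $t$, with $\e>0$ and
\[
\e(t)^{-1}=(3B_*t)^{1/3}+O(1),\qquad B=B_*+O(\e),\qquad A=O(\e).
\]
\end{lemma}

\begin{proof}
In the time variable defined by $ds=\e^3dt$, the last three equations read $\e_s=-B\e$, $B_s=A$, $A_s=G$. By \eqref{G0}, the point $(0,B_*,0)$ is an equilibrium, and there $\partial_BG=-8B_*^2$ and $\partial_AG=6B_*$. The eigenvalues in the invariant plane $\e=0$ are thus $2B_*$ and $4B_*$, and the third eigenvalue is $-B_*$. The stable manifold is therefore a smooth curve transverse to this plane. On its branch with $\e>0$ we have $(\e^{-3})'=3B=3B_*+O(\e)$. Integration gives the result.
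\end{proof}

From now on $P=P(t)$ is this orbit. In particular, $\e^3$ is comparable to $1/t$, and $\us(t)$ is supported in $|x|\lesssim t^{1/3}\log^2t$.

\section{Propagation estimates for the linearized flow}\label{sec:lin}

We consider real radial solutions $\vec w\in C([t_1,T];\Hi)$ of
\begin{equation}\label{lin}
(\Box+1)w=\big(f'(\us)+W_2\big)w+h,\qquad\vec w(T)=0 .
\end{equation}
Here $W_2$ is a given potential which vanishes on the support of $\us$ and satisfies $|W_2|\lesssim t^{-2}$. It is needed only for Theorem~\ref{thm2}.

\begin{proposition}\label{prop:lin}
There are $t_0$ and $K_0$ with the following property. Let $K\ge K_0$ and $t_0\le t_1\le T$. If $\|\vec w(t)\|_\Hi\le1$ and $\|h(t)\|\le C_ht^{-K}$ on $[t_1,T]$, then
\[
\|\vec w(t)\|_\Hi\le C(K,C_h)\,t^{3-K}\qquad\text{on }[t_1,T].
\]
\end{proposition}

Put $\mathcal J=\jap D^{-1}$ and
\[
\zeta=e^{-i\theta}(\partial_tw+i\jap Dw),\qquad N(t)=\|\zeta(t)\|_* .
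\]
Then $\|\vec w\|_\Hi=\|\zeta\|\le N/\e$. Multiplication by $W_2$ is $O_*(t^{-2}/\e)$. By Lemmas \ref{lem:star} and \ref{lem:app}(ii),
\begin{equation}\label{zeta}
\partial_t\zeta=i(\jap D-\omega)\zeta-\tfrac i2\,\varpi(\theta)\,q\,\mathcal J\big(\zeta-e^{-2i\theta}\bar\zeta\big)+O_*(\e^3)\zeta+e^{-i\theta}h .
\end{equation}
The quadratic forms used below, and their derivatives along \eqref{zeta}, are bounded on $L^2$. The computations are therefore justified by regularization.

\subsection{Averaging}
Let $\varpi_0$ and $\varpi_1$ be the mean values of $\varpi$ and $\varpi e^{-2i\theta}$. They are real. By the definition of $c_1$ and an integration by parts,
\[
\varpi_0-\varpi_1=\frac2\pi\int_0^\pi\varpi\sin^2\theta\,d\theta=p,\qquad
\varpi_0+\varpi_1=\frac2\pi\int_0^\pi\varpi\cos^2\theta\,d\theta=1 .
\]
So the average over $\theta$ of the first two terms in \eqref{zeta} is the operator
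\[
\mathcal A(a+ib)=-K_-b+iK_+a,\qquad K_+=\jap D-\omega-\tfrac p2q\mathcal J,\qquad K_-=\jap D-\omega-\tfrac12q\mathcal J .
\]
Let $\Pi$ be a smooth radial Fourier multiplier, supported in $|\xi|\le1$ and equal to one for $|\xi|\le\frac12$.

\begin{lemma}[Normal form]\label{lem:nf}
There is an operator $\Gamma(t)$, which is $O_*(\e^2)$ and has norm $O(\e^2)$ on $L^2$, such that $\tilde\zeta=\zeta-\Gamma\zeta$ satisfies
\[
\partial_t\tilde\zeta=\mathcal A\tilde\zeta+\mathcal T+\mathcal F,\qquad
\mathcal T=\tfrac i2(\varpi e^{-2i\theta}-\varpi_1)\,q\,\mathcal J(1-\Pi)\bar\zeta,
\]
with $\|\mathcal F\|_*\lesssim\e^3N+\|h\|$.
\end{lemma}

\begin{proof}
Let $s_1(\theta,\xi)$ and $s_2(\theta,\xi)$ be the $\pi$-periodic solutions with mean zero of
\begin{align*}
\partial_\theta s_1&=-\tfrac i2(\varpi-\varpi_0)\jap\xi^{-1},\\
\partial_\theta s_2-2i(\jap\xi-1)s_2&=\tfrac i2(\varpi e^{-2i\theta}-\varpi_1)\jap\xi^{-1}\Pi(\xi).
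\end{align*}
The right sides contain only the modes $e^{2ij\theta}$ with $j\ne0$, and $0\le\jap\xi-1<\frac12$ on the support of $\Pi$. So $s_1$, $s_2$ and their $\theta$-derivatives exist and are bounded. Set
\[
\Gamma\zeta=q\big(s_1(\theta,D)\zeta+s_2(\theta,D)\bar\zeta\big).
\]
We have $\partial_tq=O_*(\e^5)$ and $\omega=1+O(\e^2)$. By \eqref{zeta} and Lemma~\ref{lem:star},
\[
\big(\partial_t-i(\jap D-\omega)\big)\Gamma\zeta
=q\Big(\partial_\theta s_1\,\zeta+\big(\partial_\theta s_2-2i(\jap D-1)s_2\big)\bar\zeta\Big)+O_*(\e^3)\zeta+O_*(\e^2)h .
\]
The main term on the right is the oscillating part of \eqref{zeta}, minus $\mathcal T$. Subtract this identity from \eqref{zeta}. Replacing $\zeta$ by $\tilde\zeta$ in the averaged potential costs $O_*(\e^4)\zeta$.
\end{proof}

The term $\mathcal T$ cannot in general be removed in this way, since it resonates where $\jap\xi$ is an integer. But waves with such frequencies leave the oscillon quickly.

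\subsection{The propagation observable}
Let $\Pi_0(\xi)=\Pi(4\xi)$ and $\zeta_{\rm hi}=(1-\Pi_0)\zeta$, so that $\|\zeta_{\rm hi}\|\lesssim N$. Define
\[
\mathcal M(t)=\sum_{j=1}^n\Re\big(\arctan(\e x_j)\,v_j(D)\zeta_{\rm hi},\zeta_{\rm hi}\big),\qquad
I(t)=\|\jap{\e x}^{-1}\zeta_{\rm hi}\|^2 .
\]
A Fourier multiplier whose symbol is bounded together with all its derivatives is bounded for the norm $\|\jap{\e x}^{-1}\cdot\|$, uniformly in $\e$.

\begin{lemma}[Propagation estimate]\label{lem:mor}
We have $|\mathcal M|\lesssim N^2$ and, for some $c>0$,
\[
-\mathcal M'\ge c\,\e I-C\e^2N^2-C\|h\|N .
\]
\end{lemma}

\begin{proof}
The first bound is clear. By \eqref{zeta}, the $L^2$ norm of $(\partial_t-i(\jap D-\omega))\zeta_{\rm hi}$ is $O(\e^2N+\|h\|)$. Also, $\partial_t\arctan(\e x_j)=O(\e^3)$. The second derivatives of $\jap\xi$ are bounded, so Taylor's formula on the Fourier side gives
\[
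i[\jap D,\arctan(\e x_j)]=\e\jap{\e x_j}^{-2}v_j(D)+O(\e^2),\qquad[v_j(D),\jap{\e x_j}^{-2}]=O(\e)
\]
as operators on $L^2$. Therefore
\[
-\mathcal M'=\e\sum_j\|\jap{\e x_j}^{-1}v_j(D)\zeta_{\rm hi}\|^2+O(\e^2N^2+\|h\|N).
\]
The frequencies of $\zeta_{\rm hi}$ satisfy $|\xi|\ge\frac18$. Hence $\zeta_{\rm hi}=\sum_jm_j(D)v_j(D)\zeta_{\rm hi}$, where the $m_j$ are smooth symbols of order zero equal to $v_j/|v|^2$ on that set. So the last sum is at least $cI$.
\end{proof}

The operators $\mathcal JK_\pm$ are symmetric. Write $\tilde\zeta=a+ib$, and set
\[
H=(\mathcal JK_+a,a)+(\mathcal JK_-b,b),\qquad\mathcal E=H-C_1\e\mathcal M .
\]

\begin{lemma}\label{lem:energy}
If $C_1$ is sufficiently large, then $\mathcal E'\ge-C\e^3N^2-C\|h\|N$.
\end{lemma}

\begin{proof}
The bilinear form associated with $H$ is bounded for $\|\cdot\|_*$. The term $\mathcal A\tilde\zeta$ contributes
\[
-2(\mathcal JK_+a,K_-b)+2(\mathcal JK_-b,K_+a)=0
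\]
to $H'$. The time dependence of $\omega$ and $q$ contributes $O(\e^5\|\zeta\|^2)=O(\e^3N^2)$. On $L^2$ we have $\mathcal JK_\pm=1-\mathcal J+O(\e^2)$, and $\|\mathcal T\|\lesssim\e^2N$. Lemma~\ref{lem:nf} thus gives
\[
H'=2\Re\big((1-\mathcal J)\zeta,\mathcal T\big)+O(\e^3N^2+\|h\|N).
\]
The supports of $\Pi_0$ and $1-\Pi$ are separated, so $\Pi_0q(1-\Pi)=O(\e^\infty)$ on $L^2$. We may therefore replace $\zeta$ by $\zeta_{\rm hi}$ in both factors of the inner product. Since $q\lesssim\e^2\jap{\e x}^{-2}$, we obtain
\[
|H'|\lesssim\e^2I+\e^3N^2+\|h\|N .
\]
For large $C_1$, the first term is absorbed by Lemma~\ref{lem:mor}.
\end{proof}

\subsection{The degenerate directions}
For each coordinate $P_j$, define the symplectic pairing
\[
\sigma_j=\int\big(w\,\partial_{P_j}\V\us-\partial_tw\,\partial_{P_j}\us\big)\,dx
=\Im\int\mathcal J\zeta\;\overline{e^{-i\theta}\partial_{P_j}z^\sharp}\,dx .
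\]

\begin{lemma}\label{lem:coer}
For large $t$, we have $N^2\le C\mathcal E+C\e^{-2}\sum_j\sigma_j^2$.
\end{lemma}

\begin{proof}
Write $\mathcal Ja=(a^\flat)_\e$ and $\mathcal Jb=(b^\flat)_\e$. Since $\omega\le\jap\xi$,
\[
\jap\xi(\jap\xi-\omega)\ge\tfrac12(\jap\xi^2-\omega^2)=\tfrac12(|\xi|^2+\e^2).
\]
After rescaling, this gives
\[
H\ge\frac{\e^2}2\big[(L_+a^\flat,a^\flat)+(L_-b^\flat,b^\flat)\big].
\]
Moreover, $\e\|a^\flat+ib^\flat\|_{H^1}$ is comparable to $N$. By Lemma~\ref{lem:app}(iii),
\[
|(a^\flat,Q)|+|(a^\flat,|y|^2Q)|+|(b^\flat,\rho)|\lesssim\e^{-2}\sum_j|\sigma_j|+\e\|\zeta\| .
\]
Now \eqref{Wein} yields $H\ge cN^2-C\e^{-2}\sum\sigma_j^2-C\e^2N^2$. Finally, $|\mathcal E-H|\lesssim\e N^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
Differentiate the identity
\[
\V\vec u^{\,\sharp}=(\V\us,\ \Delta\us-\us+f(\us)+r)
\]
with respect to $P_j$. The result says that $\partial_{P_j}\vec u^{\,\sharp}$ solves the linearized system with the source $(0,\partial_{P_j}r)-\sum_k(\partial_{P_j}\V^k)\partial_{P_k}\vec u^{\,\sharp}$. The linearized system preserves the symplectic form, and $W_2\,\partial_{P_j}\us=0$. Hence
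\[
\sigma_j'=-\sum_k(\partial_{P_j}\V^k)\,\sigma_k+(w,\partial_{P_j}r)-(h,\partial_{P_j}\us).
\]
By Lemma~\ref{lem:app}(i), the last two terms are $O(t^{-K})$. All the $\sigma_j$ vanish at $t=T$. The vector field $\V$ does not depend on $P_1=\theta$, so $|\sigma_1|\lesssim t^{1-K}$. For $j,k\ge2$ we have $\partial_{P_j}\V^k=O(\e^3)=O(1/t)$ and $\partial_{P_j}\V^1=O(1)$. If $K$ is large enough, Gronwall's inequality gives
\[
|\sigma_j(t)|\lesssim t^{2-K},\qquad j=1,\dots,4 .
\]
Next integrate Lemma~\ref{lem:energy} from $t$ to $T$, using $\mathcal E(T)=0$ and $2\|h(s)\|N(s)\le s\|h(s)\|^2+N(s)^2/s$. By Lemma~\ref{lem:coer},
\[
N(t)^2\le C_2\int_t^TN(s)^2\,\frac{ds}s+C(K,C_h)\,t^{14/3-2K},
\]
where $C_2$ does not depend on $K$. If $2K>C_2+5$, Gronwall's inequality gives $N\lesssim t^{7/3-K}$. Therefore $\|\vec w\|_\Hi\le N/\e\lesssim t^{3-K}$.
\end{proof}

\section{Proof of the main results}

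\begin{proof}[Proof of Theorem~\ref{thm1}]
\emph{Existence.} For large $T$, let $u_T=\us+w_T$ be the solution of \eqref{KG} with $\vec w_T(T)=0$. Then $w_T$ solves \eqref{lin} with $W_2=0$ and
\[
h=f(\us+w_T)-f(\us)-f'(\us)w_T-r .
\]
By \eqref{fLip} and the Sobolev inequality, $\|h\|\lesssim\|w_T\|_{H^1}^2+\|r\|$ as long as $\|w_T\|_{H^1}\le1$.

Fix $K\ge K_0+4$. Suppose that $\|\vec w_T(t)\|_\Hi\le t^{-K}$ on $[t_1,T]$. Then $\|h\|\lesssim t^{-2K}$, and Proposition~\ref{prop:lin} gives $\|\vec w_T(t)\|_\Hi\le Ct^{3-2K}$. This is at most $\frac12t^{-K}$ for $t\ge t_0$, after increasing $t_0$ independently of $T$. By continuity, $u_T$ exists on $[t_0,T]$ and obeys this bound there. Repeating the step $K\mapsto2K-3$, we find
\begin{equation}\label{flat}
\|\vec w_T(t)\|_\Hi=O(t^{-\infty})\qquad\text{on }[t_0,T],\text{ uniformly in }T .
\end{equation}
Along a sequence $T\to\infty$, the functions $u_T$ converge weakly in $H^1$ and strongly in $L^p_{\rm loc}$, locally uniformly in time. The limit $u=\us+w$ solves \eqref{KG} on $[t_0,\infty)$, and $w$ satisfies \eqref{flat}. Since $f(u)\in L^\infty_tL^2_x$, the pair $\vec u$ is continuous in $\Hi$.

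Take $\lambda=1/\e$. Then \eqref{profile} follows from Lemmas \ref{lem:app}(iii) and \ref{lem:orbit}. The potential energy tends to zero, so $E(\vec u)=\gamma^2M/2$.

\smallskip
\noindent\emph{Moments.} Let $R\ge4t$ and $s=R/2$. On $|x|\ge s-1$ we have $\vec u(s)=\vec w(s)$. Multiply $\vec u(s)$ by a cutoff which is supported in this region and equals one for $|x|\ge s$. The solution with these data has norm $O(R^{-\infty})$ at all times. By finite speed of propagation, it agrees with $u$ at time $t$ on $|x|\ge R$. So the $\Hi$ norm of $\vec w(t)$ on $|x|\ge R$ is $O(R^{-\infty})$. Together with \eqref{flat}, this gives
\begin{equation}\label{weighted}
\|\jap x^N\vec w(t)\|_\Hi=O(t^{-\infty})\qquad\text{for every }N\ge0 .
\end{equation}
Now \eqref{moments} follows from \eqref{ansatz} and \eqref{lead}. These formulas also give $\|\jap x^2f(\us)\|\lesssim1$, which together with \eqref{weighted} proves the bound in Remark~\ref{rem:SW}.

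\smallskip
\noindent\emph{Regularity.} Let $n\le3$. By \eqref{fLip} and the Sobolev inequality,
\[
\|f(\us+w_T)-f(\us)\|_{H^1}\lesssim\|w_T\|_{H^1}+\|w_T\|_{H^1}^{p-1}\|w_T\|_{H^2}.
\]
The free energy estimate, integrated backward from $T$, gives $\|w_T\|_{H^2}=O(t^{-\infty})$, uniformly in $T$. Hence $\|u(t)\|_{L^\infty}\lesssim\e^{n/2}$. For large $t$, therefore, $u$ solves the equation with the original function $g$.

If $n\le2$, then $f$ is smooth and $r=O(t^{-\infty})$ in every $H^k$. By induction on $k$, the same energy estimate gives $\|\vec w\|_{H^{k+1}\times H^k}=O(t^{-\infty})$ for every $k$. Interpolation with \eqref{weighted} shows that $\vec u(t)$ is a pair of Schwartz functions. A translation in time completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\tau=\sqrt{t^2-|x|^2}$. By stationary phase, the free wave with data $\vec u_+$ differs by $o(1)$ in the energy norm from $\tau^{-n/2}\Psi_0$, where
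\[
\Psi_0=\Re\big(\alpha(x/t)e^{i\tau}\big)
\]
and $\alpha$ is radial, smooth, and compactly supported in $\{0<|x/t|<1\}$.

For $\psi=\tau^{-n/2}\Psi$, equation \eqref{KG} becomes
\[
\partial_\tau^2\Psi+\Psi=\tau^{-2}\Big(\Delta_{\mathbb H}\Psi+\tfrac{n(n-2)}4\Psi+\Psi^pg(\tau^{-2}\Psi^{p-1})\Big),
\]
where $\Delta_{\mathbb H}$ is the Laplacian of the unit hyperboloid. Substitute $\Psi=\sum_k\tau^{-k}\Psi_k(\tau,x/t)$, where each $\Psi_k$ is a trigonometric polynomial in its first argument. The coefficient of $\tau^{-k-1}$ gives an equation
\[
\Psi_{k+1}''+\Psi_{k+1}-2k\Psi_k'=\text{an expression in }\Psi_0,\dots,\Psi_{k-1}.
\]
It determines the harmonics of $\Psi_{k+1}$ other than $e^{\pm i\tau}$ and, for $k\ge1$, the harmonics $e^{\pm i\tau}$ of $\Psi_k$. All coefficients are supported in the support of $\alpha$. Borel summation produces a real radial function $\psi$, supported in a region $ct\le|x|\le t$, such that
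\[
|\partial^j_{t,x}\psi|\lesssim_j t^{-n/2},\qquad\|(\Box+1)\psi-f(\psi)\|_{H^1}=O(t^{-\infty}),\qquad\|\vec\psi(t)-U_0(t,0)\vec u_+\|_\Hi\to0 .
\]
For large $t$, the supports of $\psi$ and $\us$ are disjoint. Hence $\us+\psi$ solves \eqref{KG} up to $O(t^{-\infty})$ in $H^1$. Moreover, $f'(\us+\psi)=f'(\us)+W_2$, where $W_2=f'(\psi)=O(t^{-2})$ is admissible in \eqref{lin}. The existence argument and the $H^2$ estimate in the preceding proof now apply with $\us+\psi$ in place of $\us$. They give the solution $\tilde u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $P_\delta$ be the Fourier projection on $|\xi|\le\delta$. It commutes with translations and with the unitary group $U_0$. As $\delta\to0$, it tends to zero uniformly on compact subsets of $\Hi$. Hence
\[
\Big\|P_\delta\Big(U_0(t,0)\vec v+\sum_{j=1}^J\vec\phi_j(\cdot-x_j)\Big)\Big\|_\Hi\to0\qquad\text{as }\delta\to0,
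\]
uniformly in $t$, $x_j$ and $\vec\phi_j\in\mathcal K$. On the other hand, $\lambda(t)\to\infty$. So \eqref{profile} gives $\|P_\delta\vec u(t)\|_\Hi\to\gamma\|Q\|$ as $t\to\infty$, for each $\delta>0$. The same limit holds for the solutions of Theorem~\ref{thm2} once $\delta$ is so small that $P_\delta\vec u_+=0$. Let $t\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The mass-critical powers}
It remains to verify Assumption~\ref{asp:k}. No numerical information about $Q$ is needed.

\begin{lemma}\label{lem:X}
We have $X\le(n+2)^2M$.
\end{lemma}

\begin{proof}
Put $m=(p+1)/2$ and $Z=\int Q^{p+1}=(1+\frac n2)M$. Multiplying the equation for $Q$ by $Q^p$ gives $p\int Q^{p-1}|\nabla Q|^2=X-Z$. Since $m^2\ge p$,
\[
(L_+Q^m,Q^m)=\frac{m^2}p(X-Z)+Z-pX\le-\frac{(p-1)(3p+1)}{4p}X\le-\frac34(p-1)X .
\]
Let $\alpha=(Q^m,Q)/M$, so that $Q^m-\alpha Q\perp Q$. By the Cauchy--Schwarz inequality, $\alpha^2\le Z/M$ and $(Q^m,Q^p)\le\sqrt{XZ}$. Since $L_+Q=-(p-1)Q^p$, we get
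\[
0\le\frac{\big(L_+(Q^m-\alpha Q),Q^m-\alpha Q\big)}{p-1}\le-\frac34X+2\alpha\sqrt{XZ}-\alpha^2Z .
\]
This quadratic inequality forces $\sqrt{X/Z}\le2\alpha$. Hence $X\le4Z^2/M=(n+2)^2M$.
\end{proof}

\begin{corollary}\label{cor:power}
Assumption~\ref{asp:k} holds whenever $g'(0)\ge0$. In particular, soliton resolution fails for $(\Box+1)u=|u|^{4/n}u$ in each dimension $1\le n\le4$.
\end{corollary}

\begin{proof}
The constant $\kappa$ increases with $g'(0)$. When $g'(0)=0$, the condition $\kappa>0$ reads
\begin{equation}\label{goal}
\frac{4\mu}{c_1^2}\cdot\frac XM<1 .
\end{equation}
The function $\phi=|\sin\Theta|^{p-1}\sin\Theta$ satisfies $\phi'\sin\Theta=p\,\phi\cos\Theta$. Comparing Fourier coefficients gives
\[
c_{j+2}=\frac{j-p}{j+p+2}\,c_j .
\]
So $|c_j|$ is nonincreasing, and $c_3/c_1=-1/(n+1)$.

For $n=1$, we have $\mu/c_1^2=\frac1{32}+\frac1{2400}<\frac1{30}$. The formula $Q^2=\sqrt3\operatorname{sech}2y$ gives $X/M=\frac{27}8$, and \eqref{goal} follows.

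For $n=2$, we have $\mu/c_1^2=\frac1{72}$. By Lemma~\ref{lem:X}, the left side of \eqref{goal} is at most $\frac89$.

For $n=3,4$, we have $|c_5|\le|c_3|/7$. The sum of $(j^2-1)^{-1}$ over odd $j\ge5$ is $\frac18$. By Lemma~\ref{lem:X}, the left side of \eqref{goal} is at most
\[
\frac{50}{49}\cdot\frac{(n+2)^2}{2(n+1)^2}<1 .\qedhere
\]
\end{proof}

\subsection{An equation with coercive energy and no solitons}

\begin{corollary}
Every finite energy solution of $(\Box+1)u=u^3-u^7$ on $\R^2$ is global and bounded in $\Hi$, and this equation has no solitons. Nevertheless, it has a solution with radial Schwartz data which tends to zero uniformly in space and does not scatter.
\end{corollary}

\begin{proof}
For $s\ge0$ we have $1-s+s^3\ge\frac12$. Therefore $u^2-uf(u)\ge\frac12u^2$. Integration in $u$ gives $E(\vec u)\ge\frac14\|\vec u\|_\Hi^2$, so all solutions are global and bounded. A stationary solution $\phi\in H^1$ satisfies $\int(|\nabla\phi|^2+\phi^2-\phi f(\phi))=0$, and hence vanishes. Finally, $g(s)=1-s^2$ has $g'(0)=0$. So Corollary~\ref{cor:power}, Theorem~\ref{thm1} and Corollary~\ref{cor1} apply.
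\end{proof}

\end{document}
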